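\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Rno}{\mathbf{R}^{n+1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\uP}{\overline{P}}
\newcommand{\lP}{\underline{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Wiener criteria and nonresolutivity\\ for the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
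\maketitle

\noindent{\small{\bf Abstract}.
We prove a Wiener criterion for $u_t=\Delta u^m$, $0<m\ne1$, in arbitrary
bounded open subsets of $\Rno$. For positive boundary data, upper and lower
regularity are both equivalent to one explicit condition on the thermal
capacity of the complement. When $m>1$, nonnegative data require in addition
a capacity density condition. This gives a complete characterization for
$1<m<2$, and a criterion which is sharp up to a constant for $m\ge2$.
We also show that, for every $m>1$, the nonstrict comparison principle fails
in general open sets and positive continuous functions need not be resolutive.}

\section{Introduction}

Consider the porous medium equation
\begin{equation}\label{eq-pme}
 \N u:=\bdy_tu-\Delta u^m=0
\end{equation}
in a bounded open set $\Theta\subset\Rno$, $n\ge2$. To each continuous
$f\ge0$ on $\bdy\Theta$, the Perron method assigns an upper solution $\uP f$
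and a lower solution $\lP f$. A point $\xi_0\in\bdy\Theta$ is \emph{upper
regular} if the first of the inequalities
\[
 \limsup_{\Theta\ni\xi\to\xi_0}\uP f(\xi)\le f(\xi_0),\qquad
 \liminf_{\Theta\ni\xi\to\xi_0}\lP f(\xi)\ge f(\xi_0)
\]
holds for all positive $f\in C(\bdy\Theta)$. It is \emph{lower regular for
positive (nonnegative) data} if the second holds for all positive
(nonnegative) $f\in C(\bdy\Theta)$, and \emph{regular} for such data if it is
both upper and lower regular. Our purpose is to read off these properties from
the size of the complement of $\Theta$.

For the heat equation this was done by Evans--Gariepy~\cite{EG}.
Lanconelli~\cite{La} characterized the points which are regular for all
linear uniformly parabolic equations in divergence form. His tests were
extended by Lanconelli--Tralli--Uguzzoni~\cite{LTU} and sharpened by
Jung--Kim--Lee~\cite{JKL}. For the $p$-parabolic equation,
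Avelin--Parviainen~\cite{AP} recently obtained a Wiener criterion in terms of
intrinsic capacities, and proved that continuous functions are resolutive in
every bounded open set. Their arguments use that constants can be added to
solutions, which is false for \eqref{eq-pme}.

For \eqref{eq-pme}, Ziemer~\cite{Zi} showed that the elliptic Wiener condition
is sufficient in cylinders, for data taken in a Sobolev sense.
Abdulla~\cite{Ab1}, \cite{Ab2} solved the Dirichlet problem in noncylindrical
domains under H\"older-type conditions on the boundary, and
Kinnunen--Lindqvist--Lukkari~\cite{KLL} proved resolutivity in cylinders.
The closest work to ours is Bj\"orn--Bj\"orn--Gianazza--Siljander~\cite{BBGS}.
For $m\ge1$, they characterized upper regularity by the existence of one
two-parameter family of barriers, and lower regularity for positive data by
another, and deduced the Wiener criterion for positive data in cylinders.
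They left open whether upper and lower regularity are equivalent, whether
positive and nonnegative data give the same regular points, and whether
$\lP f\le\uP f$ in general sets. We replace the barriers by explicit
conditions and answer these three questions.

Take $\xi_0=0$, write $\capa$ for thermal capacity, and set $\tau_k=2^{-k}$,
\[
 Z(\rho,\tau)=\{|x|\le\rho\}\times[-2\tau,-\tau],\qquad
 E(\rho,\tau)=Z(\rho,\tau)\setminus\Theta .
\]
Theorem~\ref{thm-pos} says that, for all $0<m\ne1$, upper regularity and lower
regularity for positive data are each equivalent to
\begin{equation}\label{eq-W}
 \limsup_{h\to\infty}\frac{\log S(h)}{h^2}=\infty,\quad\text{where }
 S(h)=\sum_{k=0}^\infty\frac{\capa E(h\sqrt{\tau_k},\tau_k)}{\tau_k^{n/2}}
 \in[0,\infty].
\end{equation}
This is a form of Lanconelli's condition, so its sufficiency is close to the
linear theory. It is necessary because the diffusivity $mu^{m-1}$ takes
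arbitrarily small values as the level of the data varies.

If $m>1$ and the data may vanish, finite speed of propagation can keep the
solution equal to zero at points arbitrarily close to $\xi_0$. We show in
Theorem~\ref{thm-nonneg} that \eqref{eq-W} together with
\begin{equation}\label{eq-R}
 \limsup_{(\rho,\tau)\to(0,0)}\frac{\capa E(\rho,\tau)}{M(\rho,\tau)}=\infty,
 \quad\text{where }M(\rho,\tau)=\rho^n\Bigl(\frac{\rho^2}{\tau}\Bigr)^{1/(m-1)},
\end{equation}
implies regularity for nonnegative data, and that the converse holds for
$1<m<2$. For $m\ge2$ we do not reach an exact characterization in general
sets: our necessary and sufficient conditions, stated with a nonlinear
capacity, differ by a constant factor. Cylinders and Petrovski\u\i-type domains
are settled for all $m>1$. In particular, the tip of a backward paraboloid is
regular for positive data but not for nonnegative data.

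The comparison principle is known in general sets when the boundary inequality
is strict~\cite{BBGS}, and under global energy assumptions by
Avelin--Lukkari~\cite{AL}. Theorem~\ref{thm-fail} shows that it is false
without such restrictions, even for positive functions which are continuous
up to the boundary. It gives a positive continuous $f$ with $\uP f<\lP f$
throughout $\Theta$, in contrast to the $p$-parabolic case.

Several of our tools are borrowed. The nonlinear capacity is a smooth variant
of the one in~\cite{AL}. The mass scale $M(\rho,\tau)$ and the use of
Aleksandrov reflection are familiar from Aronson--Caffarelli~\cite{AC} and
from the theory of waiting times, see V\'azquez~\cite{Va}.
Lemmas~\ref{lem-reach} and~\ref{lem-wait} have $p$-parabolic counterparts
in~\cite{AP}, where irregularity is also detected by potentials that stay small
along a sequence of interior points. The counterexample combines dilute
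homogenization, as in Cioranescu--Murat~\cite{CM}, with an iteration in the
spirit of Nash~\cite{Na}.

Section~\ref{S-prel} collects known results and introduces smooth potentials.
Positive data are treated in Section~\ref{S-pos} and nonnegative data in
Section~\ref{S-nonneg}. Section~\ref{S-ex} applies the criteria to cylinders
and paraboloids. The counterexample is constructed in Section~\ref{S-fail},
which depends only on Section~\ref{S-prel}. A local integral estimate is
proved in Appendix~\ref{app}.

\section{Preliminaries}\label{S-prel}

For $\xi=(x,t)$ let $\|\xi\|=\max\{|x|,|t|^{1/2}\}$ and
$\delta_r\xi=(rx,r^2t)$. We write $B_r=\{x:|x|<r\}$ and
$Q_r=\{\xi:\|\xi\|<r\}$. In Sections~\ref{S-pos}--\ref{S-ex}, the set $\Theta$
is bounded and open, and $0\in\bdy\Theta$.

We use the definitions of~\cite{BBGS}. Nonnegative continuous weak solutions
of \eqref{eq-pme} are called \emph{parabolic}. A lower semicontinuous
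$u:\Theta\to[0,\infty]$, finite on a dense set, is \emph{superparabolic} if,
for each $C^{2,\alpha}$-cylinder $Q\Subset\Theta$ and each
$h\in C(\overline Q)$ parabolic in $Q$, the inequality $h\le u$ on the
parabolic boundary implies $h\le u$ in $Q$. \emph{Subparabolic} functions are
nonnegative, finite and upper semicontinuous, and satisfy the reversed
implication. The function $\uP f$ is the infimum of the superparabolic $u$
with $\liminf u\ge f$ at every point of $\bdy\Theta$, and $\lP f$ is the
supremum of the bounded subparabolic $v$ with $\limsup v\le f$ at every point
of $\bdy\Theta$.

\begin{thm}\label{thm-known}
\textup{(\cite[Theorem~5.1, Lemma~6.4 and Theorem~3.5]{BBGS})}
Let $m>0$, $T\in\R$, and let $u$ be superparabolic and $v$ bounded and
subparabolic in a bounded open set $\Theta$.
\begin{enumerate}
\item If $\limsup v<\liminf u$ at each point of $\bdy\Theta\cap\{t<T\}$, then
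$v\le u$ in $\Theta\cap\{t<T\}$.
\item If $0\le f\in C(\bdy\Theta)$ and $\limsup v\le f$ at each point of
$\bdy\Theta\cap\{t<T\}$, then $v\le\lP f$ in $\Theta\cap\{t<T\}$.
\item If $m\ge1$, continuous weak supersolutions are superparabolic and
continuous weak subsolutions are subparabolic.
\end{enumerate}
\end{thm}

In smooth cylinders, the Dirichlet problem with nonnegative continuous data
has a unique solution, which depends monotonically and continuously on the
data \cite[Theorems~2.4 and~2.5]{BBGS}. Hence parabolic functions are both
sub- and superparabolic. Using the data $h+\eps$ and $(h-\eps)_+$, one also
sees that each of these two properties passes to locally uniform limits.
Parabolic functions are smooth where they are positive. A uniformly bounded
family of them, bounded away from zero if $m<1$, is locally equicontinuous,
see \cite{DGV} and~\cite{LSU}.

\begin{lem}\label{lem-comp}
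Let $m>0$, let $D\subset\Rno$ be open, $T\le\infty$ and
$u,v\in C(\overline D)$. Assume that on $\{\xi\in D:v>u\}$ the time is bounded
from below, $u$ and $v$ are smooth and lie between positive constants, one of
$\bdy_tu$ and $\bdy_tv$ is bounded, and $\N v\le\N u$. If $v\le u$ on
$\bdy D\cap\{t<T\}$ and $(v-u)_+\to0$ uniformly as $|x|\to\infty$, then $v\le u$
in $D\cap\{t<T\}$.
\end{lem}

\begin{proof}
Otherwise, for some $T'<T$ and every $K>0$, the function $e^{-Kt}(v^m-u^m)$
has a positive maximum over $D\cap\{t\le T'\}$. At the maximum point
$\Delta v^m\le\Delta u^m$, so $\bdy_tv\le\bdy_tu$. Therefore
\[
 K(v^m-u^m)\le mv^{m-1}\bdy_tv-mu^{m-1}\bdy_tu
 \le m|v^{m-1}-u^{m-1}|\min\{|\bdy_tu|,|\bdy_tv|\},
\]
which is impossible for large $K$.
\end{proof}

In particular, for all $m>0$, a smooth positive function $u$ is superparabolic
if $\N u\ge0$ and subparabolic if $\N u\le0$.

Let $G_a$ be the fundamental solution of $\bdy_t-a\Delta$, equal to zero for
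$t\le0$. The \emph{thermal capacity} of a compact set is
\[
 \capa K=\sup\{\mu(K):\mu\ge0,\ \supp\mu\subset K,\ G_1*\mu\le1\}.
\]
It is monotone, continuous along decreasing sequences of compact sets and
invariant under reflection in time, and $\capa\overline Q_r=Cr^n$, see
Watson~\cite[Chapter~7]{Wa}. Taking Lebesgue measure for $\mu$ gives
$\capa(H\times\{t\})\ge|H|$. Replacing $G_1$ by $G_a$ changes the capacity by
at most a factor depending on $a$ and $n$, by
Lanconelli~\cite[Proposizione~2]{La}; see also \cite[Section~1.1]{LTU}.

Let $a$ be measurable on $\Rno$, with $0<\lambda\le a\le\Lambda\lambda$. The
operator $L=\bdy_t-\Div(a\nabla\,\cdot\,)$ has a fundamental solution $\Gamma$,
which has the semigroup property and preserves mass. There are $A\ge1$ and
$\theta\in(0,1)$, depending only on $n$ and $\Lambda$, such that
\begin{gather}
 A^{-1}G_{\lambda/A}(\xi-\zeta)\le\Gamma(\xi,\zeta)\le AG_{A\lambda}(\xi-\zeta)
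 \le C\|\xi-\zeta\|^{-n},\label{eq-Aronson}\\
 |z(\xi)-z(0)|\le C(\|\xi\|/r)^\theta\sup_{Q_r}|z|
 \quad\text{if }Lz=0\text{ in }Q_r\text{ and }\xi\in Q_r,\label{eq-Nash}
\end{gather}
where $C=C(n,\lambda,\Lambda)$. These are the estimates of Aronson and Nash,
see \cite{Ar} and~\cite{FS}; the dependence on $\lambda$ follows by rescaling
time. We write $\Gamma\mu(\xi)=\int\Gamma(\xi,\zeta)\,d\mu(\zeta)$. A
\emph{source} is a bounded measurable function with compact support. If $g$ is
a source, then $\Gamma g$ is the only bounded solution of $Lz=g$ which vanishes
at early times. It is H\"older continuous, uniformly in $a$, see
\cite[Chapter~III]{LSU}.

\begin{lem}\label{lem-cap}
Let $g\ge0$ be a source and $K$ be compact. Then, with
$C=C(n,\lambda,\Lambda)$, the following hold.
\begin{enumerate}
\item If $\Gamma g\le1$, then $\iint_Kg\le C\capa(K\cap\supp g)$.
\item If $\Gamma g\ge1$ on $K$, then there is a measure $\mu\ge0$ on $K$ with
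$\capa K\le C\mu(K)$ and $\Gamma\mu\le\Gamma g$. In particular,
$\capa K\le C\|g\|_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the lower bound in \eqref{eq-Aronson} and the
comparability of the capacities. For (b), choose $\mu$ on $K$ with
$AG_{A\lambda}*\mu\le1$ and $\capa K\le C\mu(K)$. Then $\Gamma\mu\le1$. For
$\eps>0$, the function $(\Gamma\mu-\Gamma g-\eps)_+$ is a subsolution of $L$
with compact support in $\Rno\setminus K$, so it vanishes. Integrating in $x$
at a late time gives $\mu(K)\le\|g\|_1$.
\end{proof}

For $b>0$ and $0\le F\in C_0^\infty(\Rno)$, let $u[b,F]\ge b$ be the bounded
smooth solution of $\N u=F$ which equals $b$ at early times, see
\cite[Chapter~V]{LSU}. Then $u[b,F]=b+\Gamma F$, where $a=mu^{m-1}$. By
\eqref{eq-Aronson} and interior estimates, $u[b,F]-b$ and its derivatives are
bounded, tend to zero at infinity, and decay exponentially in $x$ on bounded
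time intervals. By Lemma~\ref{lem-comp}, $u[b,F]$ is nondecreasing in $b$
and~$F$.

\begin{lem}\label{lem-pot}
Let $m,b,c>0$, $b\ne c$ and $0<\eps<1$, and let $O$ be an open neighbourhood of
a compact set $K$. Then there is a smooth function $u=b+(c-b)w$ such that
\[
 0\le w\le1,\qquad w\ge1-\eps\text{ on }K,\qquad \N u=(c-b)\nu,\qquad w=\Gamma\nu,
\]
where $0\le\nu\in C_0^\infty(O)$ and $\Gamma$ corresponds to $a=mu^{m-1}$.
If $O\subset Q_{2r}$ and $R\ge4r$, then
\begin{equation}\label{eq-far}
 w\le C(r/R)^n\quad\text{outside }Q_R,\qquad C=C(n,m,b,c).
\end{equation}
\end{lem}

We call $u$ a \emph{$(b,c)$-potential of $K$ in $O$ with accuracy $\eps$}.

\begin{proof}
Take $\zeta,V\in C_0^\infty(O)$ with values in $[0,1]$, such that $\zeta=1$ on
$K$ and $V=1$ on $\supp\zeta$. Solve $\N u=jV(c-u)$ with $u=b$ at early times.
One of the constants $b$ and $c$ is a subsolution and the other a
supersolution, and there is a smooth solution between them
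\cite[Chapter~V]{LSU}. Put $\nu=jV(1-w)$ and $\psi=b+(c-b)(1-\eps)\zeta$.
If $c>b$, then $\N\psi\le jV(c-\psi)$ for large $j$, and Lemma~\ref{lem-comp}
gives $\psi\le u$. If $c<b$, both inequalities are reversed. In either case
$w\ge(1-\eps)\zeta$. Finally, $\|\nu\|_1\le Cr^n$ by Lemma~\ref{lem-cap}(a),
so \eqref{eq-far} follows from \eqref{eq-Aronson}.
\end{proof}

\section{The Wiener criterion for positive boundary data}\label{S-pos}

\begin{thm}\label{thm-pos}
Let $0<m\ne1$. The following statements about the point $0\in\bdy\Theta$ are
equivalent\/\textup{:}
\begin{enumerate}
\item it is upper regular\/\textup{;}
\item it is lower regular for positive data\/\textup{;}
\item condition \eqref{eq-W} holds\/\textup{;}
\item it is regular for $\bdy_tu=a\Delta u$ for every constant $a>0$.
\end{enumerate}
\end{thm}

The equivalence of (c) and (d) is a reformulation of a result in~\cite{La}.
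We write
\[
 E_{k,h}=E(h\sqrt{\tau_k},\tau_k)\quad\text{and}\quad
 \gamma_{k,h}=\tau_k^{-n/2}\capa E_{k,h},
\]
so that $\gamma_{k,h}\le Ch^n$ for $h\ge1$. The next estimate is of the same
kind as \cite[Theorem~1.2]{LTU}. We give a short direct proof.

\begin{prop}\label{prop-decay}
Assume \eqref{eq-W}, and fix $b,c,r>0$ and $0<\delta<\frac14$. Then there is
$s>0$ such that $w\ge1-4\delta$ in $Q_s$ for every $(b,c)$-potential
$b+(c-b)w$ of $\overline Q_r\setminus\Theta$ with accuracy at most $\delta$.
\end{prop}

\begin{proof}
Constants in this proof depend only on $n,m,b,c,r$ and $\delta$. Let
$w_k=\Gamma(\nu\chi_{\{t<-\tau_k\}})$ and $p_k=w_k(0)$. Then
$0\le w_k\le w_{k+1}\le w\le1$, and $w_k=w$ for $t\le-\tau_k$. By
\eqref{eq-Nash} there is $\sigma\in(0,r)$ such that
\begin{equation}\label{eq-wk}
 |w_k-p_k|\le\delta\quad\text{in }Q_{\sigma\sqrt{\tau_k}},\qquad k\ge0.
\end{equation}
Given $h\ge1$, choose a positive integer $l\le Ch$ with $2h2^{-l/2}\le\sigma$.
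Then $E_{k+l,h}\subset Q_{\sigma\sqrt{\tau_k}}\subset Q_r$ for all $k\ge0$.

Suppose that $p_N\le1-3\delta$ for some $N$. For $k\le N$ we then have
\[
 w_{k+l}-w_k\ge(1-\delta)-(p_k+\delta)\ge\delta\quad\text{on }E_{k+l,h}.
\]
The left-hand side is the potential of a nonnegative source. Apply
Lemma~\ref{lem-cap}(b), evaluate at the origin and use \eqref{eq-Aronson}.
This gives
\[
 p_{k+l}-p_k\ge C^{-1}e^{-Ch^2}\gamma_{k+l,h}.
\]
The sum of the left-hand sides over $0\le k\le N$ is at most $l$. Adding the
terms $\gamma_{k,h}$ with $k<l$, we obtain
\[
 \sum_{k=0}^N\gamma_{k,h}\le C_0e^{C_0h^2},
\]
where $C_0$ is independent of $h$, $N$ and $w$. By \eqref{eq-W}, we can fix $h$
and $N$ for which this fails. For that $N$, every $w$ satisfies
$p_N>1-3\delta$. By \eqref{eq-wk} we may take $s=\sigma\sqrt{\tau_N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-pos}]
(c) $\Rightarrow$ (b).
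Let $f\in C(\bdy\Theta)$ be positive, $0<b<\min f$ and $b<c<f(0)$. Choose $R$
so that $f>c$ on $\bdy\Theta\cap\overline Q_R$. Let $u_j$ be $(b,c)$-potentials
of $K=\overline Q_r\setminus\Theta$ in sets $O_j\subset Q_{2r}$ shrinking to
$K$, with accuracies tending to zero. By \eqref{eq-far}, we can fix $r$ so
small that $u_j\le\min f$ outside $Q_R$ for all $j$. Since $u_j$ is parabolic
outside $\overline O_j$, a subsequence converges locally uniformly in $\Theta$
to a subparabolic function $u\le c$. It satisfies $\limsup u\le f$ on
$\bdy\Theta$, so $u\le\lP f$. By Proposition~\ref{prop-decay}, $u(\xi)\to c$
as $\xi\to0$. Now let $c\to f(0)$.

(c) $\Rightarrow$ (a).
Take instead $b>\max f$ and $f(0)<c<b$. The same construction gives a
superparabolic $u\ge\uP f$ which tends to $c$ at the origin.

(a) $\Rightarrow$ (c) and (b) $\Rightarrow$ (c).
Suppose that \eqref{eq-W} fails. As $S$ is nondecreasing, there is $\alpha>0$
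with $S(h)\le Ce^{\alpha h^2}$ for $h\ge1$. Let $\{b,c\}=\{d,2d\}$. For
$(b,c)$-potentials, \eqref{eq-Aronson} holds with $\Lambda=2^{|m-1|}$ and
$\lambda=m\min\{b^{m-1},c^{m-1}\}$. Since $m\ne1$, we can fix $d>0$ so that
$\beta:=1/(8A\lambda)>\alpha$. Then
\[
 \omega(k_0):=\sum_{k\ge k_0}\sum_{h=1}^\infty e^{-\beta(h-1)^2}\gamma_{k,h}
 \to0\quad\text{as }k_0\to\infty.
\]
Let $r^2=\tau_{k_0}$, $0<2\tau<r^2$ and
$K=(\overline Q_r\setminus\Theta)\cap\{t\le-\tau\}$. Let $u=b+(c-b)w$ be a
potential of $K$ with accuracy $\frac14$ in a set
$O\subset B_{2r}\times(-2r^2,-\tau/2)$. By \eqref{eq-Aronson} and
Lemma~\ref{lem-cap}(a),
\[
 w(0)\le C\sum_{k\ge k_0}\sum_{h\ge1}\tau_k^{-n/2}e^{-\beta(h-1)^2}
 \capa\bigl(\overline O\cap Z(h\sqrt{\tau_k},\tau_k)\bigr).
\]
Only a finite set of pairs $(k,h)$, independent of $O$, is needed here. Taking
$O$ close enough to $K$, we thus get $w(0)\le C\omega(k_0)+r$. On the other
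hand, the semigroup property and \eqref{eq-Aronson} give
\[
 w(0)\ge\int\Gamma(0,(y,-2\tau))w(y,-2\tau)\,dy
 \ge C^{-1}\min_{|y|\le\sqrt\tau}w(y,-2\tau).
\]
The constants do not depend on $k_0$ or $\tau$. Fix $k_0$ large. Then for every
$\tau$ there is $\zeta_\tau\in\overline B_{\sqrt\tau}\times\{-2\tau\}$ with
$w(\zeta_\tau)\le\frac14$. Since $w\ge\frac34$ on $K$, we have
$\zeta_\tau\in\Theta$.

Let $f=b+(c-b)g$, where $g$ is continuous, $-\frac14\le g\le\frac12=g(0)$ and
$g=-\frac14$ outside $Q_r$. Then $f$ is positive and independent of $\tau$, and
$g<w$ on $\bdy\Theta\cap\{t<-\tau\}$. If $(b,c)=(d,2d)$, then $u$ is
superparabolic and Theorem~\ref{thm-known}(a) yields
\[
 \lP f(\zeta_\tau)\le u(\zeta_\tau)\le\tfrac54d<\tfrac32d=f(0).
\]
If $(b,c)=(2d,d)$, then $u$ is subparabolic and
$\uP f(\zeta_\tau)\ge\frac74d>\frac32d=f(0)$. Letting $\tau\to0$ shows that
both (a) and (b) fail.

(c) $\Leftrightarrow$ (d).
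The arguments above apply to $\bdy_tu=a\Delta u$, with $\Gamma=G_a$. In the
last of them one chooses $a$ small instead of choosing $d$.
\end{proof}

\section{Regularity for nonnegative boundary data}\label{S-nonneg}

In this section $m>1$ and $q=1/(m-1)$.

\begin{definition}
For a compact set $K$ and $c>0$, let
\[
 \CC_c(K)=\inf_{O}\,\sup\{\|F\|_1:0\le F\in C_0^\infty(O)
 \text{ and }u[b,F]\le c\text{ for some }b>0\},
\]
where $O$ runs over the open neighbourhoods of $K$. We set
\[
 \DD=\inf_{c>0}\,\limsup_{(\rho,\tau)\to(0,0)}
 \frac{\CC_c(E(\rho,\tau))}{M(\rho,\tau)}.
\]
\end{definition}

\begin{thm}\label{thm-nonneg}
Let $m>1$. There are $\eta_0,\eta_1\in(0,\infty)$, depending only on $n$ and
$m$, such that the following hold.
\begin{enumerate}
\item If \eqref{eq-W} holds and $\DD>\eta_1$, then $0$ is regular for
nonnegative data. This is the case if \eqref{eq-W} and \eqref{eq-R} hold.
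\item If $0$ is regular for nonnegative data, then \eqref{eq-W} holds and
$\DD\ge\eta_0$.
\item If $1<m<2$, then $0$ is regular for nonnegative data if and only if
\eqref{eq-W} and \eqref{eq-R} hold.
\end{enumerate}
\end{thm}

The proof needs several lemmas. By definition, $\CC_c$ is monotone and
continuous along decreasing sequences of compact sets. Multiplying $F$ by
cutoff functions shows that, for compact $H$,
\begin{equation}\label{eq-locmass}
 \iint_HF\le\CC_c(H\cap\supp F)\quad\text{if }u[b,F]\le c.
\end{equation}
We shall use the scaling
\begin{equation}\label{eq-scale}
 \tilde u(x,t)=(\tau/\rho^2)^qu(\rho x,\tau t).
\end{equation}
It preserves the equation, and it divides both the spatial integrals of $u$ and
the total mass of the source by $M(\rho,\tau)$.

\begin{lem}\label{lem-compare}
For compact $K$ we have $\capa K\le C(n,m,c)\,\CC_c(K)$. If $1<m<2$ and
$c\le1$, then also $\CC_c(K)\le C(n,m)c^{2-m}\capa K$.
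\end{lem}

\begin{proof}
A $(c/2,c)$-potential of $K$ in $O$ with accuracy $\frac12$ has an admissible
source. Lemma~\ref{lem-cap}(b) bounds its mass from below and gives the first
inequality.

For the second, let $K\subset O\Subset O'\Subset\Rno$, where $O$ and $O'$ are
open. Lemma~\ref{lem-pot} for the heat equation, with time reversed, gives a
function $0\le\varphi\le1$ which vanishes at late times and satisfies
\[
 \varphi\ge\tfrac12\text{ on }O,\qquad
 -\bdy_t\varphi-\Delta\varphi=\nu\ge0,\qquad
 \|\nabla\varphi\|_2^2\le\|\nu\|_1\le\capa\overline{O'}.
\]
Let $u=u[b,F]\le c$, with $0\le F\in C_0^\infty(O)$. Testing its equation with
$u^{2-m}-b^{2-m}$ gives $m(2-m)\|\nabla u\|_2^2\le c^{2-m}\|F\|_1$. Testing
with $\varphi$ and using $|mu^{m-1}-1|\le1$, we find that
\begin{align*}
 \tfrac12\|F\|_1
 &\le\iint(u-b)\nu+\iint(mu^{m-1}-1)\nabla u\cdot\nabla\varphi\\
 &\le c\|\nu\|_1+C\bigl(c^{2-m}\|F\|_1\|\nu\|_1\bigr)^{1/2}.
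\end{align*}
Hence $\|F\|_1\le Cc^{2-m}\capa\overline{O'}$. Now let $O'$ shrink to $K$.
\end{proof}

The next lemma says that a mass which is large compared with $M(\rho,\tau)$
makes the solution positive near the origin, uniformly as $b\to0$.

\begin{lem}\label{lem-reach}
There is $\eta_1=\eta_1(n,m)$ with the following property. For all
$\rho,\tau>0$ there are $\kappa,s>0$ such that $u[b,F]\ge\kappa$ on
$\overline Q_s$ whenever $b>0$,
$0\le F\in C_0^\infty(B_{2\rho}\times(-3\tau,-\tau/2))$ and
$\|F\|_1\ge\eta_1M(\rho,\tau)$.
\end{lem}

\begin{proof}
By \eqref{eq-scale} and monotonicity, we may assume that $\rho=\tau=1$ and
$b<1$. Let $u=u[b,F]$. We claim that $u(y,t_1)>1$ for some $|y|\ge5$ and
$t_1\in[-3,-\frac14]$. Suppose not. Take $\zeta\in C_0^\infty(B_6)$ with
$0\le\zeta\le1$ and $\zeta=1$ on $B_5$. Testing the equation with $\zeta$ and
with $(36-|x|^2)\zeta$ gives, respectively,
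\begin{gather*}
 \int_{B_5}u(x,t)\,dx\ge\|F\|_1-C\quad\text{for }-\tfrac12\le t\le-\tfrac14,\\
 2n\int_{-3}^{-1/4}\!\!\int_{B_5}u^m\,dx\,dt\le36\|F\|_1+C.
\end{gather*}
By Jensen's inequality, $(\|F\|_1-C)_+^m\le C(\|F\|_1+1)$. Since $m>1$, this is
false if $\eta_1$ is large, and the claim follows.

For $|x|\le1$, the half-space $H=\{z:|z-x|<|z-y|\}$ contains $B_2$. The
reflection of $u$ in $\bdy H$ therefore solves \eqref{eq-pme} in $H\times\R$.
By Lemma~\ref{lem-comp} it lies below $u$ there, so $u(x,t_1)\ge u(y,t_1)>1$.

Fix a nontrivial Barenblatt solution $\mathcal B$ centred at $x=0$, shifted in
time so that it is continuous for $t\ge0$ and
$\mathcal B(\,\cdot\,,0)\le\chi_{B_1}$. By Lemma~\ref{lem-comp},
$u(x,t)\ge\mathcal B(x,t-t_1)$ for $t\ge t_1$. It remains to choose
$s\le\frac12$ and $\kappa>0$ with $\mathcal B\ge\kappa$ on
$\overline B_s\times[0,4]$.
\end{proof}

In the opposite direction, small masses do not reach the origin in time. To
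show this we use the following estimate, which is proved in
Appendix~\ref{app}.

\begin{lem}\label{lem-local}
Let $u>0$ be smooth and $\N u\ge0$ on $\overline B_4\times[-2,-1]$. If
$\int_{B_4}u(x,t)\,dx\le Y\le4^{n+2q}$ for $-2\le t\le-1$, then
\[
 \int_{-2}^{-1}\!\!\int_{B_2}u^m\,dx\,dt\le CY^{1+\sigma},
\]
where $C$ and $\sigma>0$ depend only on $n$ and $m$.
\end{lem}

\begin{lem}\label{lem-wait}
There is $\eta_0=\eta_0(n,m)>0$ with the following property. Let $\rho_0>0$,
$0<b\le\eta_0\rho_0^{2q}$ and $0\le F\in C_0^\infty(\R^n\times(-1,0))$. If
\begin{equation}\label{eq-small}
 \iint_{Z(2^i\rho_0,\tau_k)}F\le\eta_0M(2^i\rho_0,\tau_k)
 \quad\text{for all integers }i,k\ge0,
\end{equation}
then $\int_{B_{\rho_0}}u[b,F](x,-\tau)\,dx\le M(\rho_0,\tau)$ for $0<\tau\le2$.
\end{lem}

\begin{proof}
Let $u=u[b,F]$. For $\rho\in\{\rho_0,4\rho_0,4^2\rho_0,\dots\}$ put
\[
 X(\rho)=\sup_{0<\tau\le2}\frac1{M(\rho,\tau)}\int_{B_\rho}u(x,-\tau)\,dx.
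\]
Given $\tau\in(0,2]$, let $I\ge0$ be the least integer with $2^I\tau\ge1$.
Testing with a cutoff function between $B_\rho$ and $B_{2\rho}$ gives
\[
 \int_{B_\rho}u(x,-\tau)\,dx\le b|B_{2\rho}|
 +\iint_{B_{2\rho}\times(-\infty,-\tau)}F
 +\frac C{\rho^2}\sum_{i=0}^{I-1}\iint_{Z(2\rho,2^i\tau)}u^m .
\]
The first two terms are at most $C\eta_0M(\rho,\tau)$, as we see by summing
\eqref{eq-small} over the $k$ with $\tau_k>\tau/2$. Assume that $X(4\rho)\le1$.
Rescale by \eqref{eq-scale} with the parameters $(\rho,2^i\tau)$, and apply
Lemma~\ref{lem-local} with $Y=4^{n+2q}X(4\rho)$. Since $qm=q+1$, this gives
\[
 \rho^{-2}\iint_{Z(2\rho,2^i\tau)}u^m
 \le C2^{-iq}M(\rho,\tau)X(4\rho)^{1+\sigma}.
\]
Hence $X(\rho)\le C_1\eta_0+C_1X(4\rho)^{1+\sigma}$ whenever $X(4\rho)\le1$.
Choose $\eta_0$ so that $2C_1\eta_0\le1$ and
$(2C_1\eta_0)^{1+\sigma}\le\eta_0$. Then $X(4\rho)\le2C_1\eta_0$ implies
$X(\rho)\le2C_1\eta_0$. Since $u$ is bounded, $X(\rho)\to0$ as $\rho\to\infty$.
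Downward induction now gives $X(\rho_0)\le1$.
\end{proof}

Let $\Pi(u)=\frac m{m-1}u^{m-1}$ be the pressure. A smooth $U>0$ satisfies
$\N U\ge0$ if and only if $p=\Pi(U)$ satisfies
\begin{equation}\label{eq-press}
 \bdy_tp\ge(m-1)p\Delta p+|\nabla p|^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-nonneg}]
(a) By Lemma~\ref{lem-compare}, \eqref{eq-R} implies $\DD=\infty$. Upper
regularity follows from Theorem~\ref{thm-pos}. For lower regularity, let
$0\le f\in C(\bdy\Theta)$. We may assume that $f(0)>0$. Fix $0<c'<c<f(0)$, and
choose $R$ so that $f>c$ on $\bdy\Theta\cap\overline Q_R$.

\emph{Step} 1. \emph{A function below $\lP f$.}
Fix $k>2\Pi(c)/R$. For unit vectors $e\in\R^n$ let
\[
 \ell_e(x,t)=k(R/2-x\cdot e)+mk^2t,
\]
and choose $r<R/2$ so that $\ell_e>\Pi(c)$ in $Q_{2r}$ for all $e$. Let $u_j$
be $(b_j,c)$-potentials of $K=\overline Q_r\setminus\Theta$ in subsets of
$Q_{2r}$ shrinking to $K$, where $b_j$ and the accuracies tend to zero. After
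passing to a subsequence, $u_j$ converges locally uniformly in $\Theta$ to a
subparabolic function $u\le c$.

The function $g(s)=1+\log(1+e^s)$ satisfies $g>\max\{1,s\}$, $0<g'<1$ and
$gg''\le g'$. Therefore $p=\eps g(\ell_e/\eps)$ satisfies \eqref{eq-press} for
every $\eps>0$. With $\eps=\Pi(b_j)$, we have $p>\Pi(b_j)$ everywhere and
$p>\Pi(c)$ on $\supp\N u_j$. Lemma~\ref{lem-comp} gives $\Pi(u_j)\le p$, and in
the limit $\Pi(u)\le(\ell_e)_+$. Thus $u=0$ when $|x|\ge R$ and
$t\le T:=\min\{R^2,R/(2mk)\}$. Also $u=0$ when $t\le-4r^2$. Hence
$\limsup u\le f$ on $\bdy\Theta\cap\{t<T\}$, and Theorem~\ref{thm-known}(b)
shows that $u\le\lP f$ in $\Theta\cap\{t<T\}$.

\emph{Step} 2. \emph{Positivity.}
Since $\DD>\eta_1$, there are $\rho$ and $\tau$ with $E(\rho,\tau)\subset K$
and $\CC_{c'}(E(\rho,\tau))>\eta_1M(\rho,\tau)$. For large $j$, the open set
$W_j=\{u_j>c'\}$ contains $K$. We can thus find a smooth $F\ge0$, supported in
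$W_j\cap(B_{2\rho}\times(-3\tau,-\tau/2))$, and $b>0$ such that
\[
 \|F\|_1\ge\eta_1M(\rho,\tau)\quad\text{and}\quad u[b,F]\le c'.
\]
Decreasing $b$, we may assume that $b\le b_j$. As $F=0$ where $u[b,F]>u_j$,
Lemma~\ref{lem-comp} gives $u[b,F]\le u_j$. By Lemma~\ref{lem-reach},
$u_j\ge\kappa$ on $\overline Q_s$, with $\kappa\in(0,c')$ and $s>0$ independent
of $j$.

\emph{Step} 3. \emph{The boundary value.}
Let $v_j$ be $(\kappa/2,c')$-potentials of $\overline Q_{r'}\setminus\Theta$ in
$W_j\cap Q_{2r'}$, with accuracies tending to zero. By \eqref{eq-far}, we can
fix $r'\le r$ so that $v_j\le\kappa$ on $\bdy Q_s$ for all $j$. Since
$\N v_j=0$ where $v_j>u_j$, Lemma~\ref{lem-comp} gives $v_j\le u_j$ in $Q_s$.
Proposition~\ref{prop-decay} now yields
\[
 \liminf_{\Theta\ni\xi\to0}\lP f(\xi)\ge\liminf_{\Theta\ni\xi\to0}u(\xi)\ge c'.
\]
Letting $c'\to f(0)$ proves (a).

(b) Condition \eqref{eq-W} follows from Theorem~\ref{thm-pos}. Suppose that
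$\DD<\eta_0$. Then there are $c>0$ and $r<\frac12$ such that
$\CC_c(E(\rho,\tau))<\eta_0M(\rho,\tau)$ for all $\rho\le r$ and $\tau\le r^2$.
Fix $\tau<r^2/2$ and let $K=(\overline Q_r\setminus\Theta)\cap\{t\le-\tau\}$.
Since $M$ increases with $\rho$,
\[
 \CC_c(K\cap Z(\rho,\tau_k))<\eta_0M(\rho,\tau_k)
 \quad\text{for all }\rho>0\text{ and }k\ge0.
\]
Choose $\rho_0\le\sqrt\tau$ with $M(\rho_0,2\tau)\le\frac c4|B_{\rho_0}|$.
If $O\Subset B_1\times(-1,-\tau/2)$ is a small enough neighbourhood of $K$,
the displayed inequalities with $\rho=2^i\rho_0$, $i\ge0$, remain true for
$\overline O$ in place of $K$, because finitely many of them imply the rest.

Let $u$ be a $(b,c)$-potential of $K$ in $O$ with accuracy $\frac14$, where
$b<\min\{c,\eta_0\rho_0^{2q}\}$. By \eqref{eq-locmass} and
Lemma~\ref{lem-wait}, there is $\zeta_\tau\in B_{\rho_0}\times\{-2\tau\}$ with
$u(\zeta_\tau)\le c/4$. As $u\ge3c/4$ on $K$, we have $\zeta_\tau\in\Theta$.
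Take a continuous $f$, independent of $\tau$, with $0\le f\le c/2=f(0)$ and
$f=0$ outside $Q_r$. Then $f<u$ on $\bdy\Theta\cap\{t<-\tau\}$, and
Theorem~\ref{thm-known}(a) gives $\lP f(\zeta_\tau)\le c/4$. Letting $\tau\to0$
contradicts the lower regularity.

(c) If $1<m<2$ and \eqref{eq-R} fails, then $\DD=0$ by
Lemma~\ref{lem-compare}. Thus (c) follows from (a) and~(b).
\end{proof}

\section{Regularity of cylinders and paraboloids}\label{S-ex}

The first result extends \cite[Theorem~11.1]{BBGS} from positive to nonnegative
data. Its sufficiency part is a Perron counterpart of Ziemer's
theorem~\cite{Zi}.

\begin{thm}
Let $m>1$, $\Theta=U\times(t_1,t_2)$, $0\in\bdy U$ and $t_1<0\le t_2$. Then the
origin is regular for nonnegative data if and only if $0$ is regular for
harmonic functions in $U$.
\end{thm}

\begin{proof}
By \cite[Theorem~11.1]{BBGS}, the same equivalence holds for positive data.
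In view of Theorems~\ref{thm-pos} and~\ref{thm-nonneg}, it suffices to derive
\eqref{eq-R} from harmonic regularity. Let $\Capa$ be the $W^{1,2}$-capacity.
A compact $H\subset\R^n$ carries a measure $\mu$ of mass $\Capa H$ with
\[
 (1-\Delta)^{-1}\mu=\int_0^\infty e^{-s}e^{s\Delta}\mu\,ds\le1.
\]
By the semigroup property, the integral of $e^{s\Delta}\mu$ over any interval
of length $\tau\le1$ is at most $e$. Using the measure $\mu\otimes dt$, we get
\[
 \capa E(\rho,\tau)\ge e^{-1}\tau\Capa(\overline B_\rho\setminus U).
\]
By Wiener's criterion,
$\int_0^1\rho^{1-n}\Capa(\overline B_\rho\setminus U)\,d\rho=\infty$. Hence
$\rho^{-n-2q}\Capa(\overline B_\rho\setminus U)$ is unbounded as $\rho\to0$.
So is the quotient in \eqref{eq-R}, for each fixed $\tau\le1$.
\end{proof}

\begin{thm}\label{thm-petr}
Let $m>1$ and $\Theta=\{(x,t):|x|<\phi(-t),\ -t_0<t<0\}$, where $\phi$ is
continuous and strictly increasing on $[0,t_0]$, and $\phi(0)=0$.
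\begin{enumerate}
\item The origin is regular for nonnegative data if and only if
$\liminf_{\tau\to0}\phi(\tau)/\sqrt\tau=0$.
\item If $\phi(\tau)^2=\tau(\log\log(1/\tau))^\gamma$, where $\gamma\ge0$ and
$t_0$ is small, then the origin is regular for positive data if and only if
$\gamma<1$.
\end{enumerate}
\end{thm}

For $0\le\gamma<1$, the origin is thus regular for positive data but not for
nonnegative data.

\begin{proof}
If $\rho\ge2\phi(\tau)$, then $E(\rho,\tau)$ contains
$(\overline B_\rho\setminus B_{\rho/2})\times\{-\tau\}$, so
\begin{equation}\label{eq-ann}
 \capa E(\rho,\tau)\ge C^{-1}\rho^n.
\end{equation}

(a) If the lower limit is zero, then $\phi(\tau_k)^2/\tau_k\to0$ along a
subsequence. Using \eqref{eq-ann} with $\rho=\sqrt{\tau_k}$ and with
$\rho=2\phi(\tau_k)$, we obtain $S(1)=\infty$ and \eqref{eq-R}. Hence
Theorem~\ref{thm-nonneg} applies.

Otherwise $\phi(\tau)^2\ge\delta\tau$ on $[0,t_0]$ for some $\delta>0$. With
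$k=1/(2n(m-1)+4)$ and $\eps>0$, the function $p=k(|x|^2+\eps)/(-t)$ satisfies
\eqref{eq-press} for $t<0$. Let $\Pi(c)=k\delta$ and $f=c(1+t/t_0)$. Then
$\Pi(f)<p$ on $\bdy\Theta\cap\{t<0\}$, so $\Pi(\lP f)\le p$ by
Theorem~\ref{thm-known}(a). Letting $\eps\to0$ gives $\lP f(0,t)=0$ for
$-t_0<t<0$, whereas $f(0)=c$.

(b) If $\gamma\ge1$, then $E_{k,h}$ is empty for $k>Ce^{h^2}$. Hence
$S(h)\le Ch^ne^{h^2}$ and \eqref{eq-W} fails. If $0<\gamma<1$, then
\eqref{eq-ann} gives $S(h)\ge C^{-1}\exp((h/2)^{2/\gamma})$ for large $h$. If
$\gamma=0$, it gives $S(2)=\infty$. Now apply Theorem~\ref{thm-pos}.
\end{proof}

\section{Failure of the nonstrict comparison principle}\label{S-fail}

\begin{thm}\label{thm-fail}
Let $m>1$. There are a nonempty bounded open set $\Theta\subset\Rno$ and
positive functions $u,v\in C(\overline\Theta)$ such that $u$ is superparabolic
and $v$ is subparabolic in $\Theta$, and
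\[
 u=v\text{ on }\bdy\Theta,\qquad u<v\text{ in }\Theta.
\]
In particular, $f=u|_{\bdy\Theta}$ satisfies $\uP f<\lP f$ everywhere in
$\Theta$.
\end{thm}

We start from two functions with $u<v$ at some point, which fail to be a
supersolution and a subsolution only on a compact set. We then modify them
repeatedly, so that the failure occurs only where $v-u$ is smaller and smaller.

Fix a smooth $\Phi:\R\to\R$ such that $\Phi(s)=s^m$ on $[\frac12,5]$ and
$0<\lambda\le\Phi'\le\Lambda\lambda$. For $b\in\R$ and a source $F$ of any
sign, let $U[b,F]$ be the bounded continuous weak solution of
\[
 \bdy_tU-\Delta\Phi(U)=F
\]
which equals $b$ at early times. Then $U[b,F]=b+\Gamma F$, where $a=\Phi'(U)$.
By Br\'ezis--Crandall~\cite{BC}, it is the only bounded distributional solution
for which $U-b$ vanishes at early times and is integrable on each set
$\{t<T\}$. It tends to $b$ at infinity, and so its range is compact.

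Let $\mathcal K(F)$ consist of the functions $\Gamma F$ for all measurable $a$
with $\lambda\le a\le\Lambda\lambda$. This family is equicontinuous and
dominated by $AG_{A\lambda}*|F|$. It is therefore relatively compact for
uniform convergence on $\Rno$. Compactness and uniqueness show that
$b\mapsto U[b,F]$ is continuous in the supremum norm, and that
\begin{equation}\label{eq-lin}
 U[b,\omega F]=b+\omega\,G_{\Phi'(b)}*F+o(\omega)
 \quad\text{uniformly, as }\omega\to0.
\end{equation}

Our first lemma replaces a constant source by many tiny copies of a given
source. A \emph{box of size $\ell$} is a translate of
$[0,\ell)^n\times[0,\ell^2)$. Fix disjoint boxes $R_1,\dots,R_I$ of size
$\ell_0$, sources $F,\sigma_1,\dots,\sigma_I$ and a number $\beta>0$. Divide
each $R_i$ into boxes of size $\ell=\ell_0/N$, called \emph{cells}, and define
$r$ by $r^n=\beta\ell^{n+2}$. Note that $r/\ell\to0$ as $N\to\infty$. For the
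cell $C_z\subset R_i$ with centre $z$, put
\[
 \sigma_z(\xi)=r^{-2}\sigma_i(\delta_{1/r}(\xi-z))\quad\text{and}\quad
 g_z=\sigma_z-\beta\Bigl(\iint\sigma_i\Bigr)\chi_{C_z}.
\]
For large $N$, the function $g_z$ vanishes outside $C_z$. Moreover
$\iint g_z=0$ and $\|g_z\|_1\le C\ell^{n+2}$.

\begin{lem}\label{lem-hom}
Let $u=U[b,F]$ and $u_N=U[b,F+\sum_zg_z]$. Then, uniformly as $N\to\infty$,
\[
 u_N(\xi)=\begin{cases}
 u(\xi)+o(1),&\text{if }\xi\notin\bigcup_iR_i,\\
 U[u(z),\sigma_i](\delta_{1/r}(\xi-z))+o(1),&\text{if }\xi\in C_z\subset R_i.
 \end{cases}
\]
\end{lem}

\begin{proof}
Let $\Gamma_N$ correspond to $a=\Phi'(u_N)$, and put $\bar u_N=b+\Gamma_NF$.
Then $u_N=\bar u_N+\sum_z\Gamma_Ng_z$. Apply \eqref{eq-Nash} to the adjoint
solution $\Gamma_N(\xi,\cdot\,)$, and use \eqref{eq-Aronson} and $\iint g_z=0$.
This gives
\[
 |\Gamma_Ng_z(\xi)|\le C\ell^{n+2+\theta}\|\xi-z\|^{-n-\theta}
 \quad\text{if }\|\xi-z\|>2n\ell.
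\]
The sum over these cells is $O(\ell^\theta)$, since $\|\cdot\|^{-n-\theta}$ is
locally integrable. The number of remaining cells is bounded. For them we use
$\Gamma_N\chi_{C_z}\le\ell^2$ and
\begin{equation}\label{eq-spike}
 |\Gamma_N\sigma_z(\xi)|\le C(1+\|\xi-z\|/r)^{-n},
\end{equation}
where the right-hand side is $O(\ell^2)$ outside $C_z$. Altogether,
\begin{equation}\label{eq-dec}
 u_N=\bar u_N+\sum_z\chi_{C_z}\Gamma_N\sigma_z+O(\ell^\theta).
\end{equation}

By \eqref{eq-spike} and \eqref{eq-dec}, the $u_N$ are uniformly bounded and
$u_N-\bar u_N\to0$ in $L^1_{\rm loc}$. Also $\sum_zg_z\to0$ in distributions.
Every uniform limit point of $\bar u_N\in b+\mathcal K(F)$ therefore solves the
equation with source $F$, and equals $u$. Thus $\bar u_N\to u$ uniformly, which
proves the first case.

For the second, fix $i$ and consider any sequence of centres $z_N\in R_i$. The
functions $y_N(\xi)=(\Gamma_N\sigma_{z_N})(z_N+\delta_r\xi)$ belong to
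$\mathcal K(\sigma_i)$. Every subsequence has a further subsequence along which
$z_N\to z$ and $y_N\to y$ uniformly. The rescaled cells
$\delta_{1/r}(C_{z_N}-z_N)$ exhaust $\Rno$, and on them \eqref{eq-dec} gives
\[
 u_N(z_N+\delta_r\xi)=u(z)+y(\xi)+o(1)\quad\text{uniformly}.
\]
There the left-hand side solves the equation with source $\sigma_i+O(r^2)$.
Hence $u(z)+y=U[u(z),\sigma_i]$. Since
$U[u(z_N),\sigma_i]\to U[u(z),\sigma_i]$ uniformly, the second case follows.
\end{proof}

\begin{definition}
A \emph{pair} is a map $\bu=(U[b_1,F_1],U[b_2,F_2])$ from $\Rno$ to $\R^2$. Its
\emph{background} is $(b_1,b_2)$, its \emph{masses} are $\iint F_1$ and
$\iint F_2$, and its \emph{defect set} $\Sigma(\bu)=\Sigma(F_1,F_2)$ is the
essential support of $(F_1)_-+(F_2)_+$. The pair is
\emph{$\Omega$-admissible} if $\bu(\Sigma(\bu))\subset\Omega$. It is a
\emph{pump} if $\iint F_1<0<\iint F_2$.
\end{definition}

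Outside the defect set, the first component is a supersolution and the second
is a subsolution. We use the maximum norm on $\R^2$.

\begin{lem}\label{lem-replace}
Let $\bu$ be a pair, let $\Omega\subset\R^2$ and $O\supset\Sigma(\bu)$ be open,
and let $\eta>0$. Assume that for each $\xi\in\Sigma(\bu)$ there is an
$\Omega$-admissible pump $\bv_\xi$ with background $\bu(\xi)$ and range in an
open set $V_\xi$. Then there is an $\Omega$-admissible pair $\bu'$, with the
same background and masses as $\bu$ and with $\Sigma(\bu')\subset O$, such that
every $\zeta\in\Rno$ satisfies one of the following\/\textup{:}
\begin{enumerate}
\item $|\bu'(\zeta)-\bu(\zeta)|<\eta$\textup{;}
\item $\zeta\in O$ and $\bu(\zeta),\bu'(\zeta)\in V_\xi$ for some
$\xi\in\Sigma(\bu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\eta_\xi>0$ so that the $2\eta_\xi$-neighbourhoods of
$\bv_\xi(\Sigma(\bv_\xi))$ and $\bv_\xi(\Rno)$ lie in $\Omega$ and $V_\xi$,
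respectively. There is a neighbourhood $O_\xi\subset O$ of $\xi$ such that, for
$z\in O_\xi$, the pair with background $\bu(z)$ and the sources of $\bv_\xi$ is
uniformly within $\eta_\xi$ of $\bv_\xi$. In particular $\bu(z)\in V_\xi$.

Cover $\Sigma(\bu)$ by finitely many boxes $R_i$ of a fine grid, each contained
in some $O_{\xi_i}$. Let $(F_1,F_2)$ and $(\sigma_{i,1},\sigma_{i,2})$ be the
sources of $\bu$ and $\bv_{\xi_i}$. Since the latter are pumps, we can choose
$\beta$ so large that
\[
 F_1-\beta\iint\sigma_{i,1}\ge0\ge F_2-\beta\iint\sigma_{i,2}
 \quad\text{for all }i.
\]
Apply Lemma~\ref{lem-hom} to both components, with this $\beta$ and the same
$N$, and call the resulting pair $\bu'$. The background and masses are
unchanged. By the choice of $\beta$, the set $\Sigma(\bu')$ is contained in the
union of the sets $z+\delta_r\Sigma(\bv_{\xi_i})\subset C_z\subset R_i$. For
large $N$, (a) holds outside the boxes, while
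\[
 |\bu'(\zeta)-\bv_{\xi_i}(\delta_{1/r}(\zeta-z))|<2\eta_{\xi_i}
 \quad\text{for }\zeta\in C_z\subset R_i.
\]
This gives both the admissibility and (b) in the boxes.
\end{proof}

The next lemma is where we exploit that the diffusivity differs between levels.
A short pulse changes a solution by an amount almost independent of the
diffusivity, whereas the effect of a long steady source is inversely
proportional to it.

\begin{lem}\label{lem-linear}
If $0<a_1<a_2$, then there are sources $\sigma_1$ and $\sigma_2$ with
$\iint\sigma_1<0<\iint\sigma_2$ and
\begin{equation}\label{eq-gain}
 G_{a_1}*\sigma_1>G_{a_2}*\sigma_2\quad\text{on }\Sigma(\sigma_1,\sigma_2).
\end{equation}
\end{lem}

\begin{proof}
Fix $0\le\psi\in C_0^\infty(\R^n)$ with $\int\psi=1$, and $a\in(a_1,a_2)$. Let
$k(x,t)=\int_0^te^{s\Delta}\psi(x)\,ds$. As $t\to\infty$, this has a positive
finite limit if $n\ge3$, and is asymptotic to $(\log t)/4\pi$ if $n=2$, in both
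cases uniformly on $\supp\psi$. Hence there is $T_0>0$ such that
\[
 k(x,a_1(t+T_0))>\frac a{a_2}k(x,a_2(t+T_0))\ge\frac a{a_2}k(x,a_2t),
 \qquad x\in\supp\psi,\ t\ge0.
\]
For $0\le t\le T$, the outer terms are the two sides of \eqref{eq-gain} for the
sources
\[
 \bigl(a_1\psi(x)\chi_{(-T_0,T)}(t),\ a\psi(x)\chi_{(0,T)}(t)\bigr).
\]
These sources therefore satisfy \eqref{eq-gain}. For large $T$, their masses
$M_1$ and $M_2$ obey $0<M_1<M_2$. Choose $M_0$ and $\eta\in(0,1)$ with
$M_1<(1-\eta)M_0<M_0<M_2$.

Next let $\sigma=\eps^{-1}\psi(x)\chi_{(0,\eps)}(t)$, where $0<\eps<1$, and
consider the sources
\[
 \bigl(\eta\psi(x)\chi_{(-2,-1)}(t)-\sigma,\ -\sigma\bigr).
\]
Their defect set is $\supp\psi\times[0,\eps]$. On it,
$|G_{a_1}*\sigma-G_{a_2}*\sigma|\le C\eps$, while
$G_{a_1}*(\psi\chi_{(-2,-1)})$ has a positive lower bound independent of
$\eps$. So \eqref{eq-gain} holds for small $\eps$. The rescaling
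$\sigma_j\mapsto r^{-2}\sigma_j\circ\delta_{1/r}$ with $r^n=M_0$ preserves
\eqref{eq-gain}, and turns the masses into $-(1-\eta)M_0$ and $-M_0$.

Finally, translate this second set of sources far away in space and add it to
the first. The masses then have the required signs. The strict inequality
\eqref{eq-gain} survives, because the potentials vanish at infinity.
\end{proof}

Let $\Omega_\eps=\{(b_1,b_2):b_2-b_1<\eps\}$.

\begin{prop}\label{prop-pump}
Let $J=(\alpha_1,\alpha_2)\subset[\frac12,5]$ and $\eps>0$. Then every
$p\in J^2$ is the background of an $\Omega_\eps$-admissible pump with range in
$J^2$.
\end{prop}

\begin{proof}
Let $\mathcal A$ be the set of $p\in J^2$ for which such a pump exists. It is
open, by the continuous dependence on the background. Using small sources, we
see that it contains $J^2\cap\Omega_\eps$. Moreover, if $p$ is the background
of an $\mathcal A$-admissible pump with range in $J^2$, then $p\in\mathcal A$.
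This follows from Lemma~\ref{lem-replace} with $\Omega=\Omega_\eps$,
$V_\xi=J^2$ and $\eta$ small.

Suppose that $\mathcal A\ne J^2$, and let
\[
 H(b_1,b_2)=\frac1{b_1-\alpha_1}+\frac1{\alpha_2-b_2}.
\]
The sublevel sets of $H$ in $J^2\setminus\Omega_\eps$ are compact. Hence $H$
attains its minimum over $J^2\setminus\mathcal A$ at some $p=(b_1,b_2)$, and
$b_2\ge b_1+\eps$. Write $\nabla H(p)=(-h_1,h_2)$, where $h_1,h_2>0$. The
numbers $a_j=mb_j^{m-1}$ satisfy $a_1<a_2$, so Lemma~\ref{lem-linear} provides
sources $\sigma_1$ and $\sigma_2$. For $\omega>0$, let $\bu$ be the pump with
background $p$ and sources $\omega\sigma_j/h_j$. By \eqref{eq-lin},
\[
 H(\bu)=H(p)-\omega(G_{a_1}*\sigma_1-G_{a_2}*\sigma_2)+o(\omega).
\]
For small $\omega$, the range of $\bu$ thus lies in $J^2$, and $H(\bu)<H(p)$ on
the compact set $\Sigma(\bu)=\Sigma(\sigma_1,\sigma_2)$. By the minimality of
$p$, the pump $\bu$ is $\mathcal A$-admissible. Hence $p\in\mathcal A$, a
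contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fail}]
Let $F$ be the source of a $(1,3)$-potential of $\{0\}$ with accuracy
$\frac14$, and let $v_0=U[1,F\chi_{\{t<0\}}]$. Then $1\le v_0\le3$ and
$v_0(0)\ge\frac52$. We can thus fix $\xi^*=(0,t^*)$ with $t^*>0$ and
$v_0(\xi^*)>\frac94$. The pair $\bu_0=(2,v_0)$ has background $(2,1)$, and its
defect set lies in $O:=\Rno\setminus\{\xi^*\}$.

Put $\eps_k=2^{-k-4}$. We construct $\Omega_{\eps_k}$-admissible pairs
$\bu_k=(u_k,v_k)$, $k\ge1$, with defect sets in $O$. To obtain $\bu_{k+1}$, we
apply Lemma~\ref{lem-replace} to $\bu_k$ with $\Omega=\Omega_{\eps_{k+1}}$ and
$\eta=\eps_{k+1}$. The pumps are chosen as follows.

For $k=0$ we use Proposition~\ref{prop-pump} with $J=(\frac34,4)$ and take
$V_\xi=J^2$. Then $\bu_1$ has range in $(\frac34,4)^2$. For $k\ge1$, let
$\xi\in\Sigma(\bu_k)$ and $(b_1,b_2)=\bu_k(\xi)$, so that $b_2<b_1+\eps_k$.
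If $b_2>b_1$, we use Proposition~\ref{prop-pump} with
$J=(b_1-\eps_k,b_1+\eps_k)$. If $b_2\le b_1$, we use any pump with sufficiently
small sources. In both cases we can take $V_\xi$ to be an open square of side
$2\eps_k$. Therefore
\[
 \sup_{\Rno}|\bu_{k+1}-\bu_k|\le2\eps_k,\qquad k\ge1.
\]
Since $\sum_{k\ge1}2\eps_k=\frac18$, all the functions take their values in
$[\frac58,\frac{33}8]$. In particular, all the intervals $J$ lie in
$[\frac12,5]$, as required.

The pairs $\bu_k$ converge uniformly to a continuous map $(u,v)$, which tends
to $(2,1)$ at infinity. Hence $\Theta=\{v>u\}$ is open and bounded, and $u=v$
on $\bdy\Theta$. At $\xi^*$, each component has changed by at most
$\sum_{k\ge1}\eps_k=\frac1{16}$ in total, so $\xi^*\in\Theta$.

Let $\Theta'\Subset\Theta$ be open. For large $k$ we have $v_k-u_k>\eps_k$ in
$\Theta'$, and so $\Sigma(\bu_k)\cap\Theta'=\emptyset$. Then $u_k$ is a weak
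supersolution and $v_k$ a weak subsolution of \eqref{eq-pme} in $\Theta'$. By
Theorem~\ref{thm-known}(c) and the uniform convergence, $u$ is superparabolic
and $v$ is subparabolic in $\Theta'$, and hence in $\Theta$. Finally,
$\uP f\le u<v\le\lP f$ in $\Theta$, by the definition of the Perron solutions.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem-local}}\label{app}

Let $\eps=1/(2n)$ and $l=(m+\eps)/(2\eps)$. Take $\zeta\in C_0^\infty(B_4)$
with $0\le\zeta\le1$ and $\zeta=1$ on $B_2$. Double integrals are over
$B_4\times(-2,-1)$. Put
\[
 g=u^{(m-\eps)/2}\zeta^l\quad\text{and}\quad
 I=\iint u^{m+\eps}\zeta^{2l}=\iint g^2u^{1/n}.
\]
Multiply $\N u\ge0$ by $u^{-\eps}\zeta^{2l}$ and integrate by parts. This gives
\[
 \eps m\iint u^{m-2-\eps}|\nabla u|^2\zeta^{2l}
 \le CY^{1-\eps}+C\iint u^{m-1-\eps}|\nabla u|\zeta^{2l-1}.
\]
Note that $(2l-2)/(2l)=(m-\eps)/(m+\eps)$. By Young's and H\"older's
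inequalities,
\[
 \iint|\nabla g|^2\le CY^{1-\eps}+C\iint u^{m-\eps}\zeta^{2l-2}
 \le CY^{1-\eps}+CI^{(m-\eps)/(m+\eps)}.
\]
At each time, H\"older's and Sobolev's inequalities yield
\[
 \int_{B_4}g^2u^{1/n}\,dx\le Y^{1/n}\|g\|_{L^{2n/(n-1)}(B_4)}^2
 \le CY^{2\eps}\int_{B_4}|\nabla g|^2\,dx.
\]
Hence $I\le CY^{1+\eps}+CY^{2\eps}I^{(m-\eps)/(m+\eps)}$. Young's inequality
and the bound on $Y$ now give
$I\le C(Y^{1+\eps}+Y^{m+\eps})\le CY^{1+\eps}$. With
$\vartheta=(m-1)/(m-1+\eps)$, we conclude by interpolation that
\[
 \int_{-2}^{-1}\!\!\int_{B_2}u^m\,dx\,dt\le I^\vartheta Y^{1-\vartheta}
 \le CY^{1+\eps\vartheta}.
\]
This proves the lemma with $\sigma=\eps\vartheta$.\qed

\end{document}
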